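\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\CFD}{\widehat{\mathit{CFD}}}
\newcommand{\CFA}{\widehat{\mathit{CFA}}}
\newcommand{\CFDD}{\widehat{\mathit{CFDD}}}
\newcommand{\CFh}{\widehat{\mathit{CF}}}
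\newcommand{\HFh}{\widehat{\mathit{HF}}}
\newcommand{\CF}{\mathit{CF}}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}

\title{Orientations for bordered Heegaard Floer homology\\ in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a 3-manifold $Y$ with parametrized boundary, Lipshitz--Ozsv\'ath--Thurston define modules $\CFD(Y)$ and $\CFA(Y)$ over a strands algebra, with coefficients in $\F_2$. We lift these invariants to $\Z$ for boundaries of every genus. We first attach a module to each nice bordered Heegaard diagram by an explicit formula in a Clifford algebra. We then cap off the diagram and express this module as a signed count of holomorphic polygons. From this we deduce that its homotopy type depends only on $Y$. Invariance over $\Z$ was open already for torus boundary, where it was conjectured by Knowles--Petkova. Finally, we prove gluing theorems which recover the integral Heegaard Floer homology of a closed 3-manifold with the canonical orientations of Abouzaid--Manolescu.
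\end{abstract}

\section{Introduction}
\subsection{Background and results}

Bordered Floer homology was introduced by Lipshitz--Ozsv\'ath--Thurston \cite{LOT1} to compute the Heegaard Floer group $\HFh$ of Ozsv\'ath--Szab\'o \cite{OS1} by cutting a 3-manifold along a surface. A pointed matched circle $\cZ$ describes a surface $F(\cZ)$ and determines a dg algebra. Manifolds bounded by this surface determine modules over the algebra, and
\[
\CFh(Y_1\cup Y_2)\simeq \CFA(Y_1)\otimes\CFD(Y_2)\,.
\]
The left hand side is defined over $\Z$, and Abouzaid--Manolescu \cite{AM} gave it canonical signs using the Lie group framings of the Heegaard tori. The right hand side is defined in \cite{LOT1} only over $\F_2$.

The closest result over $\Z$ is due to Knowles--Petkova \cite{KP}, who treat torus boundary. Building on the sign assignments of Ozsv\'ath--Stipsicz--Szab\'o \cite{OSS2}, they attach integral modules to a nice diagram, and show that their pairing gives the combinatorial group of \cite{OSS2}. Independence of the diagram is left as \cite[Conjecture 2]{KP}. Signs are also known for the nilCoxeter part of the strands algebra (Khovanov \cite{Kh}), for bordered knot invariants (Ozsv\'ath--Szab\'o \cite[\S12]{OS2}) and for the weighted torus algebra \cite{LOT5}.

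The purpose of this paper is to construct the integral modules for boundaries of any genus, to prove that they are topological invariants, and to show that they compute the holomorphically defined group $\HFh(Y;\Z)$ of \cite{AM}. Invariance does not follow formally from the theory over $\F_2$. Even the module of a solid torus has inequivalent integral lifts, see Example \ref{ex:torus}.

\subsection{Content of sections and main theorems}

In \S\ref{sec:def}, we attach an orthogonal matrix to each generator of a nice diagram and a unit vector to each bigon or rectangle. The differential multiplies a lift of the matrix to the Pin group by this vector. For grid diagrams, the idea of using lifts of permutations in this way is due to Gallais \cite{Ga}. We obtain a $\Z_2$-graded dg algebra $A(\cZ)$ over $\Z$ and a dg module $D(\cH)$ for each nice bordered diagram $\cH$.

\begin{theorem}[Theorem \ref{thm:inv}]\label{intro:inv}
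Let $Y$ be a bordered 3-manifold with boundary $-F(\cZ)$ of any genus $k\geq1$, and let $\cH$ be a nice diagram for $Y$. Up to homotopy equivalence and a shift of the grading, the $A(\cZ)$-module $D(\cH)$ depends only on $Y$. Its reduction modulo $2$ is the module $\CFD(Y)$ of \cite{LOT1}.
\end{theorem}

We denote this invariant by $\CFD(Y;\Z)$. By duality it gives a lift $\CFA(Y;\Z)$ of the type $A$ invariant.

\begin{theorem}[Theorem \ref{thm:pair}, Corollary \ref{cor:tensor}]
If $Y_1$ and $Y_2$ have boundary $-F(\cZ)$, then up to a shift of the grading
\[
\CFh(-Y_1\cup Y_2;\Z)\simeq\Hom_{A(\cZ)}\big(\CFD(Y_1;\Z),\CFD(Y_2;\Z)\big)\cong \CFA(-Y_1;\Z)\otimes_{A(\cZ)}\CFD(Y_2;\Z)\,,
\]
where the left hand side carries the canonical orientations of \cite{AM}.
\end{theorem}

We also obtain integral type $DD$ bimodules for cobordisms and a gluing formula for them (Theorem \ref{thm:cob}). So $\HFh(Y;\Z)$ can be computed by factoring mapping classes, as was done over $\F_2$ in \cite{LOT4}. All equivalences remain valid after tensoring with any commutative ring.

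In \S\ref{sec:signs}, we recall Floer theory over $\Z$ and show that the Clifford formula gives the analytic signs. We then cap off bordered diagrams with the surface of Auroux \cite{Au} and Zarev \cite{Za}. This lets us avoid orienting the moduli spaces with Reeb chord asymptotics used in \cite{LOT1}. The description of the strands algebra by straight lines and triangles, and the index argument excluding higher polygons, are due to Auroux over $\F_2$.

In \S\ref{sec:inv}, we prove Theorem \ref{intro:inv}. We place two nice diagrams in one multi-diagram and compare both modules inside its Fukaya category, so no sequence of nice diagrams joining them is needed. The gluing theorems are proved in \S\ref{sec:glue}, using the diagram of \cite{LOT3}.

\begin{remark}
For $k=1$, Theorem \ref{intro:inv} is the invariance statement of \cite[Conjecture 2]{KP} for the signs constructed here. We do not compare these signs with the axiomatic ones of \cite{KP}. We keep track of $\Z_2$-gradings only, and we do not discuss naturality.
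\end{remark}

\section*{Notation}
Isometries act on the right, $v\mapsto v^g$, and are composed from left to right. For a Euclidean space $E$, the group $\Pin(E)$ is generated by the unit vectors in the Clifford algebra with $v^2=|v|^2$. It double covers $O(E)$, and a unit vector $v$ covers the reflection $r_v$. We write $\det g=(-1)^{|g|}$. For a lift $\tilde g$ of $g$ we have
\begin{equation}\label{eq:cliff}
v\,\tilde g=(-1)^{|g|}\,\tilde g\,v^g\,.
\end{equation}
We set $\ell(g)=\Z\tilde g$, an infinite cyclic group of parity $|g|$. We regard $\Pin(E)$ as a subgroup of $\Pin(E\oplus E')$. An isometry between spaces with ordered orthonormal bases is regarded as an element of $O(n)$. The \emph{shift} of a left dg module has the same action and differential, and the opposite parity.

\section{Bordered invariants over the integers}\label{sec:def}

In this section we give the combinatorial definitions and state the invariance theorem.

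\subsection{Flows and their vectors}

Let $S$ be a compact oriented surface with boundary. An \emph{$n$-system} is an ordered set of $n$ disjoint oriented circles in $S$ such that each component of its complement meets $\partial S$. We also allow properly embedded arcs, with the understanding that each is closed up through its own $1$-handle attached to $\partial S$. Given several systems, a region of their complement is \emph{outer} if it meets $\partial S$. All domains have multiplicity zero on outer regions. A pointed closed Heegaard diagram fits this setting after removing a disc around the basepoint.

A transverse pair $(\gamma_0,\gamma_1)$ of $n$-systems is \emph{nice} if every region that is not outer is a bigon or a rectangle. For Heegaard diagrams we take $(\gamma_0,\gamma_1)=(\beta,\alpha)$. A \emph{generator} is a set of $n$ intersection points, one on each curve. A \emph{flow} from $x$ to $y$ is a domain which is an embedded bigon or rectangle with convex corners and has no point of $x$ in its interior. Its oriented boundary runs from $x$ to $y$ along $\gamma_1$ and from $y$ to $x$ along $\gamma_0$, and $x,y$ agree away from its corners.

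\begin{definition}\label{def:C}
For a generator $x$, let $g_x\in O(n)$ be the isometry which, at each point of $x$, rotates the tangent line of $\gamma_0$ clockwise onto that of $\gamma_1$ through an angle in $(0,\pi)$. Here the positive unit tangent vectors of the curves serve as bases.

For a flow $\varphi$ from $x$ to $y$, direct its $\gamma_0$-sides from $x$ to $y$. Their unit tangent vectors are, up to sign, basis vectors of $\R^n$. Let $v(\varphi)$ be their sum, scaled to length one. For a nice pair set
\begin{equation}\label{eq:diff}
C(\gamma_0,\gamma_1)=\bigoplus_x\ell(g_x)\,,\qquad \partial\tilde x=\sum_y\ \sum_{\varphi:\,x\to y}v(\varphi)\,\tilde x\,,
\end{equation}
where the term of $\varphi$ lies in the summand of $y$.
\end{definition}

To see that this makes sense, direct all sides of $\varphi$ from $x$ to $y$. At a corner in $x$, the map $g_x$ takes the direction of the $\gamma_0$-side to that of the $\gamma_1$-side. At a corner in $y$, the map $g_y$ takes it to the opposite direction. Hence $g_y=r_{v(\varphi)}g_x$.

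\subsection{The algebra}

Let $\cZ$ be a pointed matched circle of genus $k$. Number its marked points $1,\dots,4k$ starting from the basepoint, and write $p'$ for the partner of $p$. Let $V(\cZ)$ have the ordered orthonormal basis $(e_p)_{p<p'}$, and put $e_{p'}=-e_p$. A set $s$ of $k$ matched pairs spans a subspace $V_s$ with an induced ordered basis.

We recall the middle summand of the strands algebra from \cite[Chapter 3]{LOT1}. A \emph{strands diagram} $a$ from $s$ to $t$ consists of $k$ strands $p\to q$ with $p\leq q$. Its initial points represent each pair of $s$ once, and its final points represent each pair of $t$ once. The horizontal strands $p\to p$ and $p'\to p'$ are identified. The product $ab$ is the concatenation if the horizontal strands can be placed so that the ends match and no two strands cross twice. Otherwise it is zero.

A \emph{resolution} of $a$ is given by two strands $p_1\to q_1$ and $p_2\to q_2$ with $p_1<p_2\leq q_2<q_1$, such that no strand $p\to q$ has $p_1<p<p_2$ and $q_2<q<q_1$. It replaces them by $p_1\to q_2$ and $p_2\to q_1$. A horizontal strand may be used in either position.

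\begin{definition}
Let $g_a:V_s\to V_t$ send $e_p$ to $e_q$ for each strand $p\to q$. Set $A=A(\cZ)=\bigoplus_a\ell(g_a)$. The product of $\tilde a$ and $\tilde b$ is their Clifford product, placed in the summand of $ab$, and is zero if $ab=0$. The differential is
\[
\partial\tilde a=\sum_{\text{resolutions}}\frac{e_{p_2}-e_{p_1}}{\sqrt2}\;\tilde a\,,
\]
where each term lies in the summand of the resolved diagram. The idempotent $I_s$ is the horizontal diagram on $s$ with the lift $1$.
\end{definition}

\begin{lemma}
The product is associative, and $\partial(\tilde a\tilde b)=(\partial\tilde a)\tilde b+(-1)^{|a|}\tilde a\,\partial\tilde b$.
\end{lemma}
\begin{proof}
Associativity is inherited from strands diagrams and from $\Pin(k)$. For the second claim, expand each horizontal strand as the sum of its two positions, keeping the lift. This respects the product and $\partial$. So we may assume that all strands have fixed positions and that the ends of $a$ and $b$ match.

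Fix two strands of the concatenation, with initial points $p_1<p_2$, and put $v=(e_{p_2}-e_{p_1})/\sqrt2$. Each of the three expressions has at most one term resolving these two strands. By \eqref{eq:cliff}, the term is $v\tilde a\tilde b$, unless the crossing lies in $b$ and the strands also cross in $a$, when it is $-v\tilde a\tilde b$. The Leibniz rule over $\F_2$ says that zero or two of the three terms occur. If $ab\neq0$, the strands cross at most once, so the two terms are equal and lie on opposite sides. If $ab=0$, both lie on the right and they cancel.
\end{proof}

\subsection{The modules}

Let $\cH=(\Sigma,\alpha,\beta,z)$ be a bordered Heegaard diagram of genus $g$ with $-\partial\cH=\cZ$. Thus $\beta$ consists of $g$ circles, $\alpha$ consists of $2k$ arcs and $g-k$ circles, and both have connected complement. It is \emph{nice} if every region not adjacent to $z\in\partial\Sigma$ is a bigon or a rectangle. Every bordered manifold has a nice diagram, and nice diagrams are admissible \cite[Chapter 8]{LOT1}.

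Order and orient the circles. This gives based Euclidean spaces $V_\beta=\R^g$ and $V_\alpha=V(\cZ)\oplus\R^{g-k}$, where $e_p$ is the direction of the arc entering $\Sigma$ at $p$. For a generator $x$, let $s(x)$ be the set of arcs it does not occupy. Define
\[
g_x:V_{s(x)}\oplus V_\beta\longrightarrow V_\alpha
\]
by the inclusion on $V_{s(x)}$ and by clockwise rotation on $V_\beta$.

A flow $\varphi$ in the interior of $\Sigma$ has a vector $v(\varphi)\in V_\beta$ as before. A \emph{half-rectangle} from $x$ to $y$ is an embedded rectangle, with no point of $x$ in its interior, of the following form. One side is a chord $[p,q]$ of $\cZ$ with $q\neq p'$, two sides lie on $\alpha$-arcs, and one lies on $\beta$. The $\beta$-side joins a point of $x$ on the side ending at $q$ to a point of $y$ on the side ending at $p$. The generators $x,y$ agree elsewhere. If $b\in V_\beta$ is the direction of the $\beta$-side from $x$ to $y$, we put
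\[
v(\varphi)=(e_p+b)/\sqrt2\,.
\]
Let $\rho(\varphi)$ be the strands diagram from $s(x)$ to $s(y)$ whose only moving strand is $p\to q$. Then $r_{v(\varphi)}g_x=g_{\rho(\varphi)}g_y$, since both sides send $e_p$ to $e_q$ and $b$ to $-e_p$, and they agree on the orthogonal complement. For an interior flow, let $\rho(\varphi)$ be the horizontal diagram on $s(x)$.

\begin{definition}\label{def:D}
Let $D(\cH)=\bigoplus_{(a,x)}\ell(g_ag_x)$, where $x$ is a generator and $a$ is a strands diagram ending at $s(x)$. The algebra $A$ acts by left multiplication, using $\Pin(k)\subset\Pin(k+g)$. Set
\[
\partial\tilde x=\sum_y\ \sum_{\varphi:\,x\to y}v(\varphi)\,\tilde x\,,\qquad \partial(\tilde a\tilde x)=(\partial\tilde a)\tilde x+(-1)^{|a|}\tilde a\,\partial\tilde x\,.
\]
Here $\varphi$ runs over interior flows and half-rectangles, and its term lies in the summand of $(\rho(\varphi),y)$.
\end{definition}

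We show in Proposition \ref{prop:cap} that $\partial^2=0$ on $A$ and on $D(\cH)$. Modulo $2$, Definition \ref{def:D} is the description of $\CFD(\cH)$ for nice diagrams in \cite[Chapter 8]{LOT1}. By admissibility there is no cyclic sequence of flows and half-rectangles. So the generators can be numbered $x_1,\dots,x_r$ in such a way that
\begin{equation}\label{eq:cell}
\partial\tilde x_i\in\sum_{j>i}A\,\tilde x_j\,.
\end{equation}
Thus $D(\cH)$ is a finite iterated extension of shifts of the projective modules $AI_s$. A quasi-isomorphism between two such modules is a homotopy equivalence.

Changing the order or the orientations of the circles replaces $g_x$ by $hg_xh'$, for fixed $h\in O(g)$ and $h'\in O(k+g)$. By \eqref{eq:cliff}, the map $\tilde m\mapsto(-1)^{|h||m|}\tilde h\tilde m\tilde h'$ commutes with the action and the differential. So these choices affect $D(\cH)$ at most by a shift.

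\begin{theorem}\label{thm:inv}
If $\cH$ and $\cH'$ are nice diagrams for the same bordered 3-manifold $Y$, then $D(\cH)$ is homotopy equivalent to $D(\cH')$ or to its shift, as a dg module over $A(\cZ)$.
\end{theorem}

\begin{definition}
We write $\CFD(Y;\Z)=D(\cH)$, and define the right dg module $\CFA(-Y;\Z)=\Hom_A(\CFD(Y;\Z),A)$.
\end{definition}

By \cite[Theorem 2]{LOT3}, the same formula over $\F_2$ gives $\CFA(-Y)$ up to homotopy equivalence. So $\CFA(-Y;\Z)$ lifts the type $A$ invariant.

\begin{example}\label{ex:torus}
For $k=1$ we get the usual torus algebra over $\Z$, with $\rho_1,\rho_3$ even and $\rho_2$ odd. The modules $D_\pm$ with one generator and $\partial x=\pm\rho_1\rho_2\,x$ both lift the invariant of a solid torus. The homology of $\Hom_A(D_+,D_+)$ is $\Z^2$, while that of $\Hom_A(D_+,D_-)$ is $\Z_2$. So $D_+$ and $D_-$ are not equivalent, even up to shift.
\end{example}

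\section{Background and signs of holomorphic polygons}\label{sec:signs}

Here we recall what we need from Floer theory, compare \eqref{eq:diff} with it, and realize $A$ and $D(\cH)$ as Floer complexes.

\subsection{Floer theory over $\Z$}

Fix a complex structure $\mathfrak j$ on $S$. An $n$-system gives a torus in $\Sym^n(S)$. It is Lagrangian for a K\"ahler form which agrees with the product form near it \cite{Pe}. The unit tangent vectors of the curves frame the torus, so it has an orientation and a spin structure. This is the Lie group structure used in \cite{AM}.

A finite collection of pairwise transverse systems is \emph{admissible} if no non-zero periodic domain is non-negative. As in \cite{OS1}, we use generic domain dependent almost complex structures close to $\Sym^n(\mathfrak j)$. They are chosen so that the diagonal $\Delta$ and the divisors $\{w\}\times\Sym^{n-1}(S)$, for one point $w$ in each region, remain holomorphic. One obtains $\Z_2$-graded groups $\CF(\gamma_0,\gamma_1)=\bigoplus_xo(x)$ and $A_\infty$ operations
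\[
\mu^d:\CF(\gamma_0,\gamma_1)\otimes\dots\otimes\CF(\gamma_{d-1},\gamma_d)\longrightarrow\CF(\gamma_0,\gamma_d)\,,
\]
which count $(d+1)$-gons of index $2-d$. We use the convention in which $\mu^1$ and $\mu^2$ obey the usual Leibniz and associativity rules when $\mu^3=0$. We need the following standard properties of the signs; see \cite[\S\S11--12]{Se}, \cite[Chapter 8]{FOOO} and \cite{AM}.

\begin{enumerate}[label=(O\arabic*)]
\item The infinite cyclic group $o(x)$ depends functorially and continuously on the pair of transverse spin Lagrangian tangent spaces at $x$. The deck transformation of either spin structure acts on it by $-1$.
\item The contribution of a rigid strip or triangle depends only on its linearized Cauchy--Riemann problem, with its spin boundary conditions and the orientation of its kernel. It is unchanged under isomorphisms, and under deformations through surjective problems.
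\item For a product there is a natural isomorphism $o(x'\times x'')\cong o(x')\otimes o(x'')$. The contribution of a rigid product of strips or triangles is the product of the contributions, up to a sign depending only on the dimensions, indices and parities.
\end{enumerate}

Two systems are \emph{equivalent} if they are related by isotopies and handleslides. We use the invariance of closed and sutured Floer homology in the following form. See \cite[\S9]{OS1} and \cite[\S9]{JTZ} for the triangle maps, and \cite{AM} for invariance with these signs.

\begin{theorem}\label{thm:closed}
Assume that the collections below are admissible.
\begin{enumerate}[label=(\roman*)]
\item If $\gamma$ and $\gamma'$ are equivalent, there is a homogeneous cycle $\theta\in\CF(\gamma,\gamma')$ such that $\mu^2(-,\theta):\CF(\delta,\gamma)\to\CF(\delta,\gamma')$ is a quasi-isomorphism for every $\delta$.
\item Let $\gamma_0,\dots,\gamma_N$ be equivalent $g$-systems on a surface of genus $g$ with one boundary component. Let $K_{ij}\subset\CF(\gamma_i,\gamma_j)$ be the summand of the torsion $\mathrm{Spin}^c$ structure. It has a $\Z$-grading with $H^*(K_{ij})\cong H^*((S^1)^g;\Z)$. A polygon with inputs in these summands has its output in one, and its index is $\deg(\mathrm{output})-\sum\deg(\mathrm{inputs})$. A product of generators of $H^0(K_{ij})$ and $H^0(K_{jl})$ generates $H^0(K_{il})$.
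\end{enumerate}
\end{theorem}

We also use some facts in complex dimension one \cite[\S\S11, 13]{Se}. A Cauchy--Riemann problem of rank one on a punctured disc is determined up to deformation by its index, and is surjective if the index is non-negative. A non-constant holomorphic strip in $S$ has positive index. A non-constant holomorphic triangle has non-negative index, and if the index is zero it is an immersion with convex corners.

\subsection{The Clifford formula}

\begin{lemma}\label{lem:line}
For each $n$ there are isomorphisms $o(x)\cong\ell(g_x)$ which depend functorially and continuously on the data in (O1). They are unique up to one sign for each parity.
\end{lemma}
\begin{proof}
The space of transverse Lagrangian pairs $(\Lambda_0,\Lambda_1)$ retracts equivariantly onto the pairs with $\Lambda_1=-i\Lambda_0$. For such a pair, multiplication by $-i$ is an isometry $\Lambda_0\to\Lambda_1$. The spin structures define its two lifts, and so a group $\ell$. For a generator $x$ this group is $\ell(g_x)$.

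There are two isomorphism classes of such spin pairs, distinguished by parity. An automorphism is a rotation of $\Lambda_0$ together with a lift to each spin structure. Since $SO(n)$ is connected, it can be joined to a pair of deck transformations. These act by the same sign on $o$ and on $\ell$. So an isomorphism chosen for one pair of each parity extends uniquely to all pairs.
\end{proof}

A holomorphic triangle for $\Sym^n(\mathfrak j)$ that avoids $\Delta$ consists of $n$ triangles in $S$. We call it \emph{split} if each of them has index zero. Split triangles are regular.

\begin{proposition}\label{prop:signs}
There are signs $\kappa(e)$ and $\lambda(e,e')$, depending only on $n$ and on $e,e'\in\Z_2$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For an admissible nice pair with $n\geq2$, we have $\mu^1(\tilde x)=\kappa(|x|)\,\partial\tilde x$, with $\partial$ as in \eqref{eq:diff}.
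\item If a split triangle has inputs $x,y$ and output $w$, then $g_w=g_xg_y$. It contributes $\lambda(|x|,|y|)\,\tilde x\tilde y$ to $\mu^2(\tilde x,\tilde y)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) In a nice diagram, the non-negative domains of index one are the flows, and each has a unique holomorphic representative; see Sarkar--Wang \cite{SW}, \cite[Theorem 7.4]{Ju} and \cite[Proposition 6.10]{OSS1}. Non-zero non-negative domains have positive index, so a flow cannot break. Its signed count is therefore independent of the almost complex structure, and we may choose $\mathfrak j$ separately for each flow.

Call the product of a fixed embedded bigon in $\C$ with the constant strip in $(\C^{n-1};i\R^{n-1},\R^{n-1})$ the \emph{standard strip}. Equip its two boundary conditions with frames $f_0,f_1\in O(n)$ that are constant with respect to the product frames. Let $v$ be the direction of the $\gamma_0$-side of the bigon from input to output, written in the frame $f_0$. If $\varphi$ is a bigon, its linearized problem deforms through surjective problems to this one, with $v=v(\varphi)$.

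Suppose $\varphi$ is a rectangle. Choose $\mathfrak j$ so that it is a Euclidean rectangle centred at $0\in\C$, with vertical $\gamma_0$-sides. On $\Sym^2(\C)$ use the coordinates $(c,u^2)$, where
\[
c=(w_1+w_2)/\sqrt2\,,\qquad u=(w_1-w_2)/\sqrt2\,.
\]
Both boundary conditions are products in these coordinates. Their first factors are $i\R$ and $\R$. Their second factors bound a bigon, namely the quotient of the rectangle by $\pm1$. The holomorphic representative is $c=0$ times this bigon. The frames given by the curves are constant with respect to the unit directions of $c$ and $u$, and the direction of the $\gamma_0$-side of the bigon is $v(\varphi)$. So we again obtain the standard strip with $v=v(\varphi)$.

By (O2), the sign comparing the analytic contribution with $\tilde x\mapsto v\tilde x$ is a continuous function of $(f_0,f_1)\in O(n)^2$. Reflecting one constant coordinate is an isomorphism of problems which changes both determinants. Hence the sign depends only on $\det f_0\det f_1$, that is, on $|x|$.

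(ii) Each of the $n$ rank one problems deforms, through invertible problems, to the constant problem for three lines of slopes $2,1,0$. For these lines the clockwise rotations compose, so $g_w=g_xg_y$. The comparison sign is a continuous function of three constant frames, invariant under the diagonal action of $O(n)$. So it depends only on $|x|$ and $|y|$.
\end{proof}

\subsection{Capping off a bordered diagram}

The next definition is a version of the Auroux--Zarev piece \cite{Au,Za}, \cite[\S4]{LOT3}.

\begin{definition}
Fix finitely many non-negative \emph{slopes}, and $R$ with $R|\sigma-\sigma'|>4k$ for any two of them. For $R'\gg R$, the \emph{cap} $P$ is obtained from $[0,R]\times[0,R']$ by identifying $(0,p+t)$ with $(0,p'-t)$ for $|t|\leq1/4$ and all marked points $p$. Write $m_p=m_{p'}$ for the image of $(0,p)$.

The \emph{ray $p$} of slope $\sigma$ is the graph of $t\mapsto p+\sigma t$. The rays $p$ and $p'$ form a straight arc through $m_p$, which we call a \emph{line}. We let $e_p$ be its direction to the right along the ray $p$. Let $b^\sigma_s$ be the system of lines of slope $\sigma$ indexed by $s$.

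To \emph{attach $\cH$ at slope $\sigma$}, we glue an interval of $\partial\Sigma\setminus\{z\}$ to the \emph{window} $\{R\}\times[\sigma R+\frac12,\sigma R+4k+\frac12]$, so that the $\alpha$-arcs close up the lines of slope $\sigma$. We denote the resulting system of $k+g$ circles by $\hat\alpha$.
\end{definition}

For $\sigma>\sigma'$, the ray $p$ of slope $\sigma$ meets the ray $q$ of slope $\sigma'$ exactly when $p\leq q$. So the generators of $(b_s^\sigma,b_t^{\sigma'})$ are the strands diagrams $a$ from $s$ to $t$, and Definition \ref{def:C} gives the isometry $g_a$. All regions meeting the left edge of the cap are outer. In particular, no side of an immersed polygon avoiding the outer regions can pass straight through a point $m_p$.

The next lemma concerns pairs in which $\gamma_0$ has lines of slope $1$ and $\gamma_1$ has lines of slope $0$. We allow a nice diagram to be attached at slope $0$, with its $\beta$-circles in $\gamma_0$. We allow another at slope $1$, with its $\beta$-circles in $\gamma_1$. A diagram whose boundary is a connected sum of two matched circles may be attached to two caps, one along each summand.

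\begin{lemma}\label{lem:flows}
Such a pair is nice and admissible. Consider a generator whose part in a cap is $a$. The flows starting from it are:
\begin{enumerate}[label=(\roman*)]
\item parallelograms in a cap, which correspond to the resolutions of $a$;
\item flows in the interior of an attached surface;
\item unions of a half-rectangle $\varphi$ with a trapezoid in a cap. Such a flow replaces $a$ by $a\rho(\varphi)$ at slope $0$, and by $\rho(\varphi)a$ at slope $1$. It exists exactly when this product is non-zero.
\end{enumerate}
\end{lemma}
\begin{proof}
A region that meets a cap and is not outer is a parallelogram, or a trapezoid joined to a boundary rectangle of an attached diagram. So the pair is nice. Two opposite sectors at $m_p$ are outer, so a periodic domain has opposite multiplicities in the remaining two. If it is non-negative, its boundary therefore contains no line. It then lies in the attached surfaces, and vanishes because they are admissible.

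A flow crossing no window is of type (i) or (ii). Suppose a flow crosses the window of slope $0$ in a segment $[p,q]$. Its adjacent piece in $\Sigma$ cannot be bounded by $\alpha$-curves and windows alone, since $\Sigma\setminus\alpha$ is connected and contains $z$. So this piece contains a side on a $\beta$-circle, and two corners.

The sides along the rays $p$ and $q$ cannot pass through $m_p$ or $m_q$, so they end at two more corners in the cap. These are all the corners. As the flow is embedded, the two corners in the cap lie on the same ray $r\leq p$ of slope $1$. Any other crossing of a window would produce further corners. So the flow is the union of a trapezoid and a half-rectangle $\varphi$, and it changes the strand $r\to p$ into $r\to q$.

A strand $r_1\to p_1$ lies inside the trapezoid exactly when $r_1<r$ and $p<p_1<q$. This is the condition for a double crossing in $a\rho(\varphi)$. The other window is treated in the same way, with the slopes exchanged and the order of the marked points reversed.
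\end{proof}

\begin{proposition}\label{prop:cap}
There are identifications $C(b^1_s,b^0_t)=I_sAI_t$ and $C(b^1_s\cup\beta,\hat\alpha)=I_sD(\cH)$ which respect $\partial$. In particular $\partial^2=0$ on $A$ and on $D(\cH)$.
\end{proposition}
\begin{proof}
The generators and their isometries agree, so we compare the vectors of the flows in Lemma \ref{lem:flows}. In a parallelogram, the point on the ray $p_1$ moves left and the point on the ray $p_2$ moves right. Its vector is $(e_{p_2}-e_{p_1})/\sqrt2$, which gives the terms of $\partial\tilde a$.

A flow of type (iii) has the vector $v=(e_r+b)/\sqrt2$, so $v^{g_a}=v(\varphi)$. The same equality holds for a flow $\varphi$ of type (ii), since $g_a$ fixes $V_\beta$. By \eqref{eq:cliff} we get $v\tilde a\tilde x=(-1)^{|a|}\tilde a\,v(\varphi)\tilde x$, as in Definition \ref{def:D}. Finally, $\partial^2=0$ by Proposition \ref{prop:signs}(i); for $k=1$ the differential of $A$ is zero.
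\end{proof}

\subsection{The index formula and triangles in the cap}

Let $\eta$ be a line field on $S$ whose singularities are disjoint from the curves. Suppose that, apart from those in outer regions, they form a set $W$ of points of index $\frac12$. Suppose also that each curve has a continuous \emph{phase} in $[0,\pi)$, its angle from $\eta$. Give a point of $\gamma_0\cap\gamma_1$ degree $0$ if $\gamma_0$ has the larger phase there, and degree $1$ otherwise. The degree of a generator is the sum over its points. Then a polygon $u$ with multiplicities $n_w(u)$ satisfies
\begin{equation}\label{eq:index}
\ind(u)=\deg(\mathrm{output})-\sum\deg(\mathrm{inputs})+u\cdot\Delta+\sum_{w\in W}n_w(u)\,.
\end{equation}
Indeed, $\eta$ is given by a smooth quadratic differential with simple poles at $W$. Its $n$-fold product descends to a section of the squared canonical bundle of $\Sym^n(S)$. This section has simple poles along $\Delta$ and along the divisors of the points of $W$, and the phases grade the tori with respect to it. So \eqref{eq:index} is the index formula for graded Lagrangians \cite[\S11]{Se}, corrected by the intersection number with the poles; compare \cite{Au,Sa}. For holomorphic $u$, the last two terms are non-negative.

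\begin{lemma}\label{lem:triangles}
For systems of lines of decreasing slopes in $P$, every holomorphic polygon has non-negative index. For $\Sym^k(\mathfrak j)$, all triangles of index zero are split. There is exactly one with inputs $a,b$ if $ab\neq0$, and its output is $ab$. If $ab=0$, there is none.
\end{lemma}
\begin{proof}
For a constant line field all degrees vanish, so $\ind(u)=u\cdot\Delta\geq0$. A triangle of index zero thus avoids $\Delta$, and its components have index zero. No side passes through a point $m_p$. Hence each component is a Euclidean triangle, possibly constant, on three rays $p\leq q\leq r$ of the three slopes. Each such triple gives one component, except that the constant triples $(p,p,p)$ and $(p',p',p')$ give the same one. So a choice of $k$ components is a concatenation of $a$ and $b$, and it remains to decide when it avoids $\Delta$.

The Euclidean triangles are homothetic, so their holomorphic parametrizations $u_{p,q,r}$ depend linearly on $(p,q,r)\in\R^3$. Two components therefore collide exactly when $0$ lies inside the triangle $u_{p_1-p_2,\,q_1-q_2,\,r_1-r_2}$. This happens exactly when the three differences alternate in sign, that is, when the two strands cross twice.
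\end{proof}

\begin{remark}\label{rem:perturb}
This count is unchanged for almost complex structures close to $\Sym^k(\mathfrak j)$. A Gromov limit of such triangles avoids $\Delta$, so it consists of strips and triangles in the surface. The non-constant strips have positive index, and the triangles have non-negative index. As the total index is zero, the limit is an unbroken split triangle, and it is regular.
\end{remark}

\begin{lemma}\label{lem:normal}
Fix $n\geq2$. After choosing the isomorphisms of Lemma \ref{lem:line} suitably, and multiplying the operations by signs depending only on $d$ and the parities, we may assume $\kappa=\lambda=1$. The $A_\infty$ relations, (O1)--(O3) and Theorem \ref{thm:closed} are preserved.
\end{lemma}
\begin{proof}
Use a cap of genus $n$ with four slopes. Reversing the orientations of lines lets us prescribe the parities of the inputs. Associativity for three horizontal diagrams then says that $\lambda$ is a $2$-cocycle on $\Z_2$. Choose the even isomorphism so that $\lambda(0,0)=1$. Then $\lambda(e,e')=\epsilon^{ee'}$ for a sign $\epsilon$.

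The Leibniz rule for a diagram with a resolution, multiplied by a horizontal diagram, gives $\kappa(e+e')=\kappa(e)\epsilon^{e'}$. Choose the odd isomorphism so that $\kappa(0)=1$. This does not change $\lambda$, and now $\kappa(e)=\epsilon^e$.

If $\epsilon=-1$, multiply $\mu^d$ by $(\sqrt{-1})^{\,2-d+\nu-\nu_0}$, where $\nu$ is the number of odd inputs and $\nu_0\in\{0,1\}$ is the parity of the output. The exponent is even. All terms of a given $A_\infty$ relation acquire the same factor, and $\kappa,\lambda$ become $1$. The other statements are insensitive to such signs.
\end{proof}

\section{Proof of Theorem \ref{thm:inv}}\label{sec:inv}

We build one directed Fukaya category from $\cH$ and $\cH'$. In it we realize $D(\cH)$ twice as a twisted complex, once with the $\beta$-circles of each diagram, and compare the two.

\subsection{A common multi-diagram}

Two diagrams for $Y$ are related by isotopies, handleslides over circles and stabilizations \cite[Chapter 4]{LOT1}. As usual, the stabilizations can be performed first, in the region of $z$. They preserve niceness, and with a suitable orientation they replace $g_x$ by $g_x\oplus1$, so they preserve $D(\cH)$. We may thus assume that $\cH=(\Sigma,\alpha,\beta,z)$ and $\cH'=(\Sigma,\alpha',\beta',z)$ differ by isotopies and handleslides.

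\begin{lemma}\label{lem:exact}
After moving $\cH'$ by an ambient isotopy supported in the interior of $\Sigma$, there is an area form $d\vartheta$ on $\Sigma$ such that $\vartheta$ has integral zero over every circle of $\cH$ and of $\cH'$.
\end{lemma}
\begin{proof}
By admissibility there is an area form $\omega$ for which all periodic domains bounded by circles of $\cH$ have area zero \cite[Lemma 4.12]{OS1}. The integrals of a primitive over these circles then respect all homological relations. Subtracting a closed form gives a primitive $\vartheta$ for which they vanish.

Choose $\omega'$ and $\vartheta'$ in the same way for $\cH'$. By scaling $\omega'$ and changing it in a collar, we can arrange that it agrees with $\omega$ near $\partial\Sigma$ and has the same total area. By Moser's theorem we may assume $\omega'=\omega$. The closed form $\vartheta-\vartheta'$ is exact near $\partial\Sigma$, so we may take it to have compact support in the interior. The flow of its dual symplectic vector field gives the required isotopy.
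\end{proof}

Let $r$ be the number of generators of $\cH$, and put $N=4r+4$. For $0\leq i\leq N$, let $\beta^i$ be a small Hamiltonian translate of $\beta$ if $i$ is odd, and of $\beta'$ if $i$ is even. Near each circle we take generic small Hamiltonian perturbations of the graphs of $t_i\,dh$. Here the $t_i$ are monotone, and $h$ has two critical points, away from the other curves. Two copies of one circle then bound two thin bigons.

Take a cap with slopes $\sigma_0>\dots>\sigma_N>0$, and attach $\cH$ at slope $0$. Close up the arcs of $\alpha'$, with their ends slightly displaced, by the lines of a very small negative slope. After a small Hamiltonian isotopy, all curves in $\Sigma$ are in general position. With $n=k+g$, we obtain the $n$-systems
\[
L^i_s=b^{\sigma_i}_s\cup\beta^i\quad(0\leq i\leq N)\,,\qquad T=\hat\alpha\,,\qquad T'=\hat\alpha'\,.
\]
The systems $T$ and $T'$ are equivalent, since a slide of an arc over a circle has become an ordinary handleslide.

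Give $T$ and $T'$ the labels $N+1$ and $N+2$. Any collection of these systems with distinct labels is admissible. Indeed, the lines of positive slope end on the boundary, so they do not occur in the boundary of a periodic domain. The remaining lines do not occur in that of a non-negative one, by the argument at $m_p$ in Lemma \ref{lem:flows}. What is left lies in $\Sigma$ and has area zero by Lemma \ref{lem:exact}.

\begin{definition}
Let $\cF$ be the non-unital $A_\infty$ category with objects $L^i_s,T,T'$. Its morphism spaces are the Floer complexes from smaller to larger labels, and zero otherwise. We normalize its signs by Lemma \ref{lem:normal}. Let $\cA$ be the non-unital dg category with objects $(i,s)$, where $\cA((i,s),(j,t))$ is $I_sAI_t$ for $i<j$ and zero otherwise.
\end{definition}

For the systems $L^i_s$ alone, the window lies in an outer region. Polygons with boundary on these systems therefore lie in $\Sym^k(P)\times\Sym^g(\Sigma)$. For such strips and triangles we use product almost complex structures.

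\subsection{Polygons for one nice diagram}

Let $\eta$ be a line field which is horizontal on $P$, tangent to $\alpha$, and transverse to $\beta$. Since $\cH$ is nice, we can choose it with one singularity of index $\frac12$ in each bigon, and all other singularities in the region of $z$. For odd $i<j$, let $\Theta_{ij}$ be the unique generator of degree zero of $(\beta^i,\beta^j)$. Its isometry is the identity. So the generators $a\times\Theta_{ij}$ span a copy of $I_sAI_t$ in $\cF(L^i_s,L^j_t)$. By Proposition \ref{prop:cap}, we also have $\cF(L^i_s,T)=I_sD(\cH)$ for odd $i$.

\begin{proposition}\label{prop:one}
For the objects $L^i_s$ with $i$ odd and the object $T$, the groups $I_sAI_t$ and $I_sD(\cH)$ form a subcategory of $\cF$. On it, $\mu^1$ and $\mu^2$ are the differentials, the product and the action of \S\ref{sec:def}, and $\mu^d=0$ for $d\geq3$. The same holds for even $i$, the object $T'$ and the module $D(\cH')$.
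\end{proposition}
\begin{proof}
The two cases are symmetric. We compute $\mu^1$ by Propositions \ref{prop:signs} and \ref{prop:cap}. The only additional flows are the pairs of thin bigons starting from $a\times\Theta_{ij}$. The two bigons of a pair have opposite vectors, so they cancel.

All inputs have degree zero, so \eqref{eq:index} shows that all polygons have non-negative index. Hence $\mu^d=0$ for $d\geq3$. For $\Sym^n(\mathfrak j)$, a triangle of index zero has an output of degree zero and avoids $\Delta$ and $W$. So it is split. We list its possible components.

1. Suppose the first two sides lie on lines. The component has multiplicity zero on the connected set $\Sigma\setminus\alpha$, which contains $z$. So it lies in $P$. By Lemma \ref{lem:triangles}, these components together compute the product of strands diagrams.

2. Suppose all three sides lie on copies of one $\beta$-circle. The component is the small triangle between the three points of degree zero. Any other domain with these corners differs from it by a combination of the thin periodic domains, and has a negative multiplicity.

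3. Suppose the first two sides lie on copies of one $\beta$-circle and the third on $T$. The corner between the first two sides is a corner of a thin bigon $B$. Pull $\eta$ back to the immersed triangle. It has no singularities, is transverse to the first two sides, and is tangent to the third. So its leaves run from the first side to the second. Near the corner they map to the short leaves across $B$, and by continuity they all do. They cannot reach the other corner of $B$, because the map is an immersion. Thus the triangle is the part of $B$ cut off by a short segment of $\alpha$. Each intersection point of the second copy with $\alpha$ determines exactly one such triangle, whose output is the nearby point of the first copy.

The components in 2 and 3 are disjoint from one another and from the cap. So the triangles are exactly those giving the product and the action of \S\ref{sec:def}. The count persists under perturbation as in Remark \ref{rem:perturb}. By Proposition \ref{prop:signs}(ii), the signs are given by Clifford multiplication.
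\end{proof}

\subsection{Comparing the two systems of $\beta$-circles}

We now allow labels of both parities. The systems $\beta^i$ are all equivalent, so Theorem \ref{thm:closed}(ii) gives complexes $K_{ij}$. Let $\tau K_{ij}\subset K_{ij}$ be the sum of the negative degree part and the cycles of degree zero. The projection $\tau K_{ij}\to H^0(K_{ij})\cong\Z$ is a quasi-isomorphism. After reversing one circle of $\beta'$ if necessary, the degree zero parts are all even.

For $i\equiv j$ modulo $2$, the point $\Theta_{ij}$ with the lift $1$ generates $H^0(K_{ij})$. Choose Lemma \ref{lem:line} in dimension $g$ so that $\lambda(0,0)=1$. These generators are then closed under products. Choose generators $\Theta_{i,i+1}$ inductively so that $\Theta_{i,i+1}\Theta_{i+1,i+2}=\Theta_{i,i+2}$, and define the remaining ones as products. We get generators with
\begin{equation}\label{eq:theta}
\Theta_{ij}\Theta_{jl}=\Theta_{il}\in H^0(K_{il})\qquad\text{for all }i<j<l\,.
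\end{equation}

\begin{proposition}\label{prop:two}
The subgroups $\cB(L^i_s,L^j_t)=I_sAI_t\otimes\tau K_{ij}$ form an $A_\infty$ subcategory $\cB\subset\cF$. There is a strict functor $\pi:\cB\to\cA$ which is a quasi-isomorphism on all morphism complexes. For labels of one parity, it is the identification of Proposition \ref{prop:one}.
\end{proposition}
\begin{proof}
By (O3) we have $\cF(L^i_s,L^j_t)=I_sAI_t\otimes\CF(\beta^i,\beta^j)$. For product almost complex structures, a rigid strip is constant in one factor, and a rigid triangle is a product of rigid triangles. So (O3), Proposition \ref{prop:signs} and Lemma \ref{lem:triangles} give
\begin{equation}\label{eq:kunneth}
\mu^1(a\otimes\xi)=\pm\,\partial a\otimes\xi\pm a\otimes\mu^1\xi\,,\qquad \mu^2(a\otimes\xi,b\otimes\zeta)=\pm\,ab\otimes\mu^2(\xi,\zeta)\,,
\end{equation}
with signs depending only on the parities.

For $d\geq3$, the projection of a rigid polygon to $\Sym^k(P)$ has non-negative index, by \eqref{eq:index} and positivity of intersections with $\Delta$. Its projection to $\Sym^g(\Sigma)$ thus has index at most $2-d<0$. By Theorem \ref{thm:closed}(ii), $\mu^d$ sends inputs from $\cB$ into $A\otimes K^{<0}$. Hence $\cB$ is a subcategory.

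It also follows that the projections to $I_sAI_t\otimes H^0(K_{ij})$ define a strict functor to a dg category. They are quasi-isomorphisms, as one sees by filtering by the number of crossings.

By \eqref{eq:theta} and \eqref{eq:kunneth}, the structure constants of this dg category in the bases $a\otimes\Theta_{ij}$ do not depend on the labels. For $i\equiv j$, the identification of Proposition \ref{prop:one} is $a\otimes\Theta_{ij}\mapsto\pm a$. By the uniqueness argument of Lemma \ref{lem:line}, this sign depends only on $|a|$. Use the same formula for all $i<j$. The resulting structure constants are those of $A$ for odd labels by Proposition \ref{prop:one}, and hence for all labels.
\end{proof}

\subsection{The homotopy equivalence}

Write $D=D(\cH)$ and $D'=D(\cH')$. We work with twisted complexes \cite[\S3]{Se}, and write their products on cohomology from left to right.

By \eqref{eq:cell}, any increasing sequence of $r$ labels turns $D$ into a twisted complex over $\cA$. Namely, place $x_j$ at the object with the $j$-th label and the set $s(x_j)$, shifted by $|x_j|$. By Proposition \ref{prop:one}, the two sequences
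\[
2,4,\dots,2r\qquad\text{and}\qquad 2r+1,2r+3,\dots,4r-1
\]
give twisted complexes $E'$ and $E$ over $\cB$, respectively. The same proposition identifies
\begin{align*}
\cB(L^1_s,E)&=I_sD\,,& \cF(E,T)&=\Hom_A(D,D)\,,& \cF(L^1_s,T)&=I_sD\,,\\
\cB(L^0_s,E')&=I_sD\,,& \cF(E',T')&=\Hom_A(D,D')\,,& \cF(L^0_s,T')&=I_sD'\,.
\end{align*}
In each row the product of the first two groups is evaluation, up to the Koszul sign. We use three cohomology classes
\[
E'\xrightarrow{\ c\ }E\xrightarrow{\ e\ }T\xrightarrow{\ \theta\ }T'\,.
\]
Here $e$ is the identity of $D$, and $\theta$ comes from Theorem \ref{thm:closed}(i). By Proposition \ref{prop:two}, $\pi$ induces an isomorphism $H^*\cB(E',E)\cong H^*\Hom_A(D,D)$, and $c$ corresponds to the identity. Let $f:D\to D'$ be a homogeneous cycle representing $ce\theta$. Up to sign, it acts on $H^*(I_sD)$ as the composite
\begin{equation}\label{eq:comp}
H^*\cB(L^0_s,E')\xrightarrow{\ \cdot c\ }H^*\cB(L^0_s,E)\xrightarrow{\ \cdot e\ }H^*\cF(L^0_s,T)\xrightarrow{\ \cdot\theta\ }H^*\cF(L^0_s,T')\,.
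\end{equation}
The first map becomes the identity under $\pi$. The third is an isomorphism by Theorem \ref{thm:closed}(i). We show that the second is an isomorphism in two steps.

1. Let $u_i\in H^*\cB(L^i_s,L^{i+1}_s)$ correspond to $I_s$ under $\pi$. Left multiplication by it defines
\[
U_i:H^*\cF(L^{i+1}_s,T)\longrightarrow H^*\cF(L^i_s,T)\,.
\]
The composite $U_1\circ U_2$ is multiplication by $I_s$ between odd labels, so it is the identity by Proposition \ref{prop:one}. After replacing $T$ by $T'$ using $\theta$, the same holds for $U_0\circ U_1$. Hence $U_1$ is both surjective and injective, and so $U_0$ is an isomorphism.

2. By associativity we have a commutative square
\[
\begin{array}{ccc}
H^*\cB(L^1_s,E)&\xrightarrow{\ \cdot e\ }&H^*\cF(L^1_s,T)\\[2pt]
{\scriptstyle u_0\cdot}\big\downarrow&&\big\downarrow{\scriptstyle U_0}\\[2pt]
H^*\cB(L^0_s,E)&\xrightarrow{\ \cdot e\ }&H^*\cF(L^0_s,T)\,.
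\end{array}
\]
The top map is the identity of $H^*(I_sD)$, and the left map becomes the identity under $\pi$. By step 1, the bottom map is an isomorphism.

So \eqref{eq:comp} is an isomorphism for every $s$, and $f$ is a quasi-isomorphism from $D$ to $D'$ or to its shift. By \eqref{eq:cell} it is a homotopy equivalence. This proves Theorem \ref{thm:inv}.\qed

\section{Gluing theorems over the integers}\label{sec:glue}

In this section we identify morphism complexes between our modules with the complexes of glued diagrams.

\subsection{Closed manifolds}

\begin{theorem}\label{thm:pair}
Let $Y_1$ and $Y_2$ have boundary $-F(\cZ)$. Up to shift, $\Hom_A(\CFD(Y_1;\Z),\CFD(Y_2;\Z))$ is homotopy equivalent to the complex $\CFh(-Y_1\cup Y_2;\Z)$ of \cite{AM}.
\end{theorem}
\begin{proof}
Take nice diagrams $\cH_i$ for $Y_i$ of genus $g_i$, and put $D_i=D(\cH_i)$. Attach $\cH_2$ to a cap at slope $0$ and $\cH_1$ at slope $1$. Set
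\[
\gamma_0=\hat\alpha_1\cup\beta_2\,,\qquad\gamma_1=\hat\alpha_2\cup\beta_1\,.
\]
This is the Heegaard diagram of $-Y_1\cup Y_2$ used in \cite[\S\S4--5]{LOT3}. Exchanging the roles of the curves of $\cH_1$ reverses the orientation of $Y_1$, and the thickened cap is a collar of the common boundary.

The generators are the triples $(x,a,y)$, where $x$ and $y$ are generators of $\cH_1$ and $\cH_2$, and $a$ goes from $s(x)$ to $s(y)$. Write $m=(a,y)$. Clockwise rotation from $\alpha_1$ to $\beta_1$ is the negative of the inverse of clockwise rotation from $\beta_1$ to $\alpha_1$. We therefore reverse the orientations of $\beta_1$ in $\gamma_1$. With suitable orderings, the isometry of $(x,a,y)$ then has the lift
\[
\tilde x^{-1}\tilde m\in\Pin(\R^k\oplus\R^{g_1}\oplus\R^{g_2})\,.
\]
We compute its differential from Lemma \ref{lem:flows}.

First consider the flows that preserve $x$. By Proposition \ref{prop:cap} they correspond to the terms $v\tilde m$ of $\partial\tilde m$. The vector of such a flow in the glued diagram is $v^{g_x}$. By \eqref{eq:cliff}, these flows contribute $(-1)^{|x|}\tilde x^{-1}\partial\tilde m$.

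Every other flow changes $x$ to some $w$. It comes from an interior flow or half-rectangle $\varphi$ of $\cH_1$ going from $w$ to $x$. Its $\gamma_0$-sides run along the $\alpha_1$-sides of $\varphi$ in the opposite direction, and its vector is $-v(\varphi)^{g_w}$. For a half-rectangle with chord $[p,q]$, this vector is $(e_q-e_p)/\sqrt2$. Write $v(\varphi)\tilde w=\tilde\rho\tilde x$, so that $\tilde\rho\tilde x$ is the corresponding term of $\partial\tilde w$. By \eqref{eq:cliff} the flow contributes
\[
-v(\varphi)^{g_w}\,\tilde w^{-1}v(\varphi)\,\tilde\rho\,\tilde m=-(-1)^{|w|}\,\tilde w^{-1}\tilde\rho\,\tilde m\,.
\]

Identify $\tilde x^{-1}\tilde m$ with the function that sends $\tilde x$ to $\tilde m$ and vanishes on the other generators of $\cH_1$. We have shown that the differential of such a function $h$ is
\begin{equation}\label{eq:hom}
(\partial h)(\tilde w)=(-1)^{|w|}\Big(\partial\big(h(\tilde w)\big)-\sum\tilde\rho\,h(\tilde x)\Big)\,,\qquad\text{where }\partial\tilde w=\sum\tilde\rho\,\tilde x\,.
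\end{equation}
A homogeneous $f\in\Hom_A(D_1,D_2)$ satisfies $f(\tilde\rho\tilde x)=(-1)^{|f||\rho|}\tilde\rho f(\tilde x)$, and its differential is $df=\partial f-(-1)^{|f|}f\partial$. Put $h_f(\tilde x)=(-1)^{|f||x|}f(\tilde x)$. Since $|\rho|+|x|=|w|+1$, equation \eqref{eq:hom} gives $h_{df}=\partial h_f$. So we obtain an isomorphism of complexes
\begin{equation}\label{eq:iso}
\Hom_A(D_1,D_2)\cong C(\gamma_0,\gamma_1)\,.
\end{equation}
By Proposition \ref{prop:signs}(i), the Floer differential differs from $\partial$ by one sign in each parity, so it has the same homology. Finitely generated free $\Z_2$-graded complexes over $\Z$ with isomorphic homology are homotopy equivalent.
\end{proof}

\begin{corollary}\label{cor:tensor}
Up to shift, $\CFA(-Y_1;\Z)\otimes_A\CFD(Y_2;\Z)\simeq\CFh(-Y_1\cup Y_2;\Z)$.
\end{corollary}
\begin{proof}
The underlying graded module of $D_1$ is finitely generated and projective. Hence $\Hom_A(D_1,A)\otimes_AD_2\cong\Hom_A(D_1,D_2)$.
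\end{proof}

\subsection{Cobordisms}

Let $\cZ\#\cZ'$ be a connected sum of matched circles of genera $k$ and $k'$, with the points of $\cZ$ listed first. Let $\iota\in A(\cZ\#\cZ')$ be the sum of the idempotents with $k$ pairs in $\cZ$. Strands only move upwards, so $a\mapsto\iota a\iota$ is a homomorphism of dg algebras. Its image is the graded tensor product $A(\cZ)\otimes A(\cZ')$.

Let $W$ be a cobordism with boundary $-F(\cZ)\sqcup-F(\cZ')$ and a framed arc joining the two components. As in \cite{LOT2}, drilling out the arc gives a bordered manifold $W_{\mathrm{dr}}$ with boundary $-F(\cZ\#\cZ')$.

\begin{definition}
Set $\CFDD(W;\Z)=\big(A(\cZ)\otimes A(\cZ')\big)\otimes_{A(\cZ\#\cZ')}\CFD(W_{\mathrm{dr}};\Z)$.
\end{definition}

By Theorem \ref{thm:inv}, this is an invariant of $W$ up to homotopy equivalence and shift. Modulo $2$ it is the middle summand of the type $DD$ bimodule of \cite{LOT2}.

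\begin{theorem}\label{thm:cob}
If $Y$ has boundary $-F(\cZ)$, then up to shift there is a homotopy equivalence of dg modules over $A(\cZ')$
\[
\CFD(-Y\cup W;\Z)\simeq\Hom_{A(\cZ)}\big(\CFD(Y;\Z),\CFDD(W;\Z)\big)\,.
\]
\end{theorem}
\begin{proof}
Take nice diagrams $\cH_1$ for $Y$ and $\cH_2$ for $W_{\mathrm{dr}}$. Join them by a cap for $\cZ$ as in Theorem \ref{thm:pair}, using only the points of $\cZ$ in $\partial\cH_2$. The result is a nice bordered diagram $\cH_3$ for $-Y\cup W$. Attach a second cap along $\cZ'$. By Proposition \ref{prop:cap}, the sum of the resulting complexes over the idempotents of $A(\cZ')$ is $D(\cH_3)$.

The boundary segment between the two windows is outer. So the half-rectangles of $\cH_2$ that occur are those whose chords survive in $A(\cZ)\otimes A(\cZ')$. Lemma \ref{lem:flows} applies, and the computation of \eqref{eq:iso} is unchanged, with $\tilde m$ now in $\CFDD(W;\Z)$. It gives an isomorphism of complexes $f\mapsto h_f$ from the right hand side to $D(\cH_3)$.

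It remains to compare the actions of $\tilde a'\in A(\cZ')$. The lifts $\tilde a'$ and $\tilde x$ involve orthogonal subspaces, so
\[
\tilde a'\,\tilde x^{-1}\tilde m=(-1)^{|a'||x|}\,\tilde x^{-1}\tilde a'\tilde m\,.
\]
On the other hand, $h_{\tilde a'f}(\tilde x)=(-1)^{|a'||x|}\tilde a'h_f(\tilde x)$ by definition. So the isomorphism is $A(\cZ')$-linear, and Theorem \ref{thm:inv} completes the proof.
\end{proof}

\end{document}
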